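# Lower deviations and entropic repulsion of the planar Gaussian free field: sharp asymptotics and a Liouville scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional discrete Gaussian free field conditioned to have an unusually small maximum or, equivalently, to stay above a wall. Under the hard-wall conditioning, the mean height in the interior equals the usual centering of the maximum up to $O(1)$. This disproves the height prediction in a conjecture of Fels, Louidor and Wu. The recentered field converges to a non-Gaussian, conformally covariant limit: a critical Liouville field with infinite boundary values. The limit is the same for every diverging deviation. We also find the logarithm of the hard-wall probability up to $O(\log N)$, and the exact double-exponential left tail of the global maximum.

## 1. Introduction

For finite $V\subset\mathbb Z^2$, let $h^V$ be the discrete Gaussian free field (GFF). It vanishes off $V$ and has density proportional to $e^{-\mathcal E(h)/2}$, where $\mathcal E(h)=\frac14\sum_{\text{edges }xy}(h(x)-h(y))^2$. Its covariance is the random walk Green function $G_V$. Put
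$$g=\tfrac2\pi,\qquad \kappa=2\sqrt g,\qquad \alpha=\tfrac4\kappa,\qquad m(r)=\kappa\log r-\tfrac{3\kappa}8\log\log(r\vee e).$$
For $1\le r\le R$,
$$\tfrac58\kappa\log(R/r)\le m(R)-m(r)\le\kappa\log (R/r).\tag{1}$$

A *domain* is a bounded Jordan domain with Lipschitz boundary. Write $A\Subset D$ if $\overline A\subset D$, and set $D_N=\{x\in\mathbb Z^2:\operatorname{dist}_\infty(x/N,D^c)>1/N\}$. The maximum of $h^{D_N}$ is tight around $m(N)$ [BZ]. For $A\subset D$ we study the event
$$\Omega_N(\lambda)=\{h^{D_N}\ge\lambda-m(N)\text{ on }A_N\}.$$
After a sign change, this is the lower deviation $\{\max_{A_N}h^{D_N}\le m(N)-\lambda\}$. The choice $\lambda=m(N)$ is the *hard wall*.

### Previous results

For branching random walks, Chen and He [CH] found the rates of moderate and large lower deviations of the maximum, and small-ball rates for the limit of the derivative martingale. For the Gaussian walk on the binary tree, Fels, Hartung and Louidor [FHL], following Roy [Ro], obtained sharp hard-wall asymptotics and described the conditioned field. These tree models are the hierarchical approximations of the planar GFF, for which much less was known.

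* For $A\Subset D$, Bolthausen, Deuschel and Giacomin [BDG] found the leading order of the hard-wall probability. They showed that the conditioned height is $(\kappa+o(1))\log N$.
* Fels, Louidor and Wu [FLW] proved that $-\log\mathbb P(\Omega_N(\lambda))$ equals a capacity times $(\lambda-\theta\log\lambda)^2$ for large $\lambda\le e^{\sqrt{\log N}}$. Here $\theta$ lies between two unspecified positive constants. They conjectured that, as on the tree, the height falls short of $m(N)$ by a diverging amount and the recentered field is not asymptotically free.
* For the maximum over a whole square, Ding [Di] proved left-tail bounds $c\exp(-Ce^{C\lambda})$ and $C\exp(-ce^{c\lambda})$ for $\lambda\le(\log N)^{2/3}$. Deuschel [De] showed that positivity on the whole square has probability $e^{-\Theta(N)}$.

For recent work in dimension $d\ge3$, see [LS].

### New results

Let $\Lambda_\ell(x)$ be the lattice $\ell^\infty$-ball of radius $\ell$ about $x$. For $A\subset\mathbb Z^2$, let $d_A(x)=\operatorname{dist}_\infty(x,\mathbb Z^2\setminus A)$.

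**Theorem 1 (height).** There is an absolute constant $C$ such that, whenever $x\in A\subset V\subset\Lambda_R(x)$ with $R\ge1$,
$$m(d_A(x))-C\le\mathbb E[h^V(x)\mid h^V\ge0\text{ on }A]\le m(R)+C.$$

Let $\Phi^D$ be the continuum GFF that is the scaling limit of $h^{D_N}$, and let $G^D$ be its covariance. Let
$$\mathsf M^D(dz)=c_{\mathsf M}\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\,\varepsilon^2e^{-\alpha\Phi^D_\varepsilon(z)}dz$$
be the critical Liouville measure of $-\Phi^D$, where $\Phi^D_\varepsilon$ is a mollification; see [Po]. The universal constant $c_{\mathsf M}$ is fixed by (F6) below. For $b$ harmonic near $\overline D$, define the *Liouville law*
$$\mathcal L(D,A,b)=\text{law of }\Phi^D+b\text{ reweighted by }\exp\Big(-\int_Ae^{-\alpha b}\,d\mathsf M^D\Big).$$

For a lattice field write $X[f]=N^{-2}\sum_xX(x)f(x/N)$; for a distribution, $X[f]$ is the usual pairing. *Convergence on $A$* means convergence in law of $X[f]$ for all $f\in C_c^\infty(A)$. By linearity it is joint in $f$. Let $\operatorname{crad}(z,A)$ be the conformal radius.

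**Theorem 2 (scaling limit).** For each domain $A$ there is a random distribution $\Psi_A$ with the following properties. Let $D=A$ or $D\Supset A$, and let $\lambda_N\to\infty$ at any rate.

1. Given $\Omega_N(\lambda_N)$, the field $h^{D_N}-\lambda_N$ converges on $A$ to $\Psi_A$.
2. As $\lambda\to\infty$, $\mathcal L(D,A,-\lambda)$ converges on $A$ to $\Psi_A$.
3. If $F:A\to A'$ is a conformal bijection of domains, then $\Psi_{A'}\circ F-\kappa\log|F'|$ has the law of $\Psi_A$.
4. There is a universal constant $c_\star$ such that, if $x_N/N\to z\in A$,
$$\mathbb E[h^{D_N}(x_N)\mid\Omega_N(\lambda_N)]=\lambda_N+\kappa\log\operatorname{crad}(z,A)+c_\star+o(1).$$
5. $\Psi_A$ is not Gaussian.

In particular, under the hard wall, $h^{D_N}-m(N)$ converges to a limit that does not depend on $D$. Infinite boundary values are those of Liouville theory on the pseudosphere [ZZ]. We make no claim about the exact formulas proposed there.

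**Theorem 3 (probability in the bulk).** Let $A\Subset D$, and let
$$\mathrm{Cap}=\inf\Big\{\tfrac14\int|\nabla\psi|^2:\psi\in H^1_0(D),\ \psi=1\text{ on }A\Big\}.$$
Uniformly for large $N$ and $2\le\lambda\le N$,
$$-\log\mathbb P(\Omega_N(\lambda))=\tfrac12\mathrm{Cap}\,\big(\lambda-m(N)+m(N/\lambda)\big)^2+O(\lambda).$$
In particular,
$$-\log\mathbb P(h^{D_N}\ge0\text{ on }A_N)=\tfrac4\pi\mathrm{Cap}\Big((\log N)^2-\tfrac{11}4\log N\log\log N\Big)+O(\log N).$$
Under the hard wall, the mean height averaged over the normalized equilibrium measure of $A_N$ is $m(N)-\kappa\log\log N+O(1)$.

So the diverging deficit predicted in [FLW] occurs at the edge of the wall, but not in its interior.

**Theorem 4 (left tail of the global maximum).** Let $M_N$ be the maximum of the GFF on $V_N=(0,N)^2\cap\mathbb Z^2$. Then $-\log\mathbb P(M_N\le m(r))\asymp N/r$ uniformly for $1\le r\le cN$. There is $\sigma\in(0,\infty)$ such that
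$$-\log\mathbb P(M_N\le m(r))\sim\sigma N/r\qquad\text{as }\min(r,N/r)\to\infty.\tag2$$
Consequently:

* $-\log\mathbb P(M_N\le m(N)-\lambda)\sim\sigma e^{\sqrt{\pi/8}\,\lambda}$ for $1\ll\lambda\ll\log N$.
* $-\log\mathbb P(M_N\le x\kappa\log N)\sim\sigma N^{1-x}(x\log N)^{-3/8}$ for fixed $x\in(0,1)$.
* $-\log\mathbb P(\mathsf M^D(D)\le\varepsilon)\sim3(\sigma/4)^{4/3}\varepsilon^{-1/3}$ as $\varepsilon\to0$, for $D=(0,1)^2$.

These answer the planar versions of the three questions in [CH]. We do not compute $c_\star$ or $\sigma$.

**Method.** We study the conditioned mean first and deduce the probabilities from it. Minus the Laplacian of the mean is the force exerted by the wall. In two dimensions, a force of order one lifts the mean by order one at any scale. A maximum principle then bounds the mean from below, regardless of boundary values. This is modeled on the Keller–Osserman bound for $\Delta v=e^v$ [Ke, Os]. Our uniqueness proof is modeled on the classical comparison of boundary blow-up solutions in slightly smaller and larger domains.

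## 2. Tools

Constants $c,C>0$ may change from line to line and may depend on the fixed domains. Let $\bar f(x)$ be the average of $f$ over the four neighbors of $x$, and let $\Delta f=\bar f-f$. Then $\mathcal E(f,f')=\langle f,-\Delta f'\rangle$. Let $\partial V$ be the outer boundary of $V$. Let $H_V\varphi$ equal $\varphi$ off $V$ and be harmonic in $V$.

For a boundary condition $\varphi$ and a wall $w:V\to[-\infty,\infty)$, define
$$Q(V,\varphi,w)=\text{law of }h^V+H_V\varphi\text{ conditioned to be}\ge w,\qquad S_V(w)=-\log\mathbb P(h^V\ge w).$$
We call $S_V(w)$ the *cost* of $w$. The wall "$t$ on $A$" equals $-\infty$ off $A$. The Markov property says that under $Q(V,\varphi,w)$, given the field $h$ off $U\subset V$, its law is $Q(U,h,w|_U)$.

We use standard discrete potential theory [LL]: Green function estimates, and the Harnack, mean value, gradient and Poincaré inequalities. We also use the following known results.

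**(F1) Monotonicity** [Pr]. The law on $\mathbb R^V$ with density proportional to $e^{-\mathcal E(h)/2+\langle j,h\rangle}1_{h\ge w}$ satisfies the FKG inequality. It is stochastically increasing in the source $j$ and in $w$. In particular, $Q(V,\varphi,w)$ increases in $\varphi$ and $w$. We write $\preceq$ for stochastic order.

**(F2) Log-concavity.** The cost $S_V$ is convex (Prékopa). Under $Q(V,\varphi,w)$, the Brascamp–Lieb inequality [BrL], applied also to linear tilts, gives
$$\operatorname{Var}\langle h,f\rangle\le\langle f,G_Vf\rangle,\qquad \mathbb Ee^{\langle h-\mathbb Eh,f\rangle}\le e^{\langle f,G_Vf\rangle/2}.$$
Each $\langle h,f\rangle$ has a log-concave law, so it is at most its mean with probability at least $1/e$ (Grünbaum).

**(F3) Symmetric convex sets.** Let $K,K'$ be such sets. Then $\mathbb P(h^V\in K\cap K')\ge\mathbb P(h^V\in K)\mathbb P(h^V\in K')$ [Ry]. The probability $\mathbb P(h^V\in K)$ decreases in $V$ (Anderson). For $f$ supported in $V$, the Cameron–Martin formula and Jensen's inequality give $\mathbb P(h^V-f\in K)\ge e^{-\mathcal E(f)/2}\mathbb P(h^V\in K)$.

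**(F4) Tightness.** The sequence $M_N-m(N)$ is tight [BZ]. For $R\subset U\subset V$, we have $\mathbb P(\max_Rh^U>s)\le2\mathbb P(\max_Rh^V>s)$ [Di].

**(F5) Small sets** ([BDZ, Lemma 3.8] with (F4)). For $R\subset D_N$ and $\lambda\ge0$,
$$\mathbb P\big(\max_Rh^{D_N}\ge m(N)-\lambda\big)\le C(|R|/N^2)^{1/2}e^{\alpha\lambda}.$$

**(F6) Extremal process** [BL1, BL2]. Biskup and Louidor proved that the extremal process converges to a decorated Cox process directed by the critical Liouville measure, which is a.s. finite. We use the resulting void probabilities. If $A\subset D$ are domains, $w\in C(\overline D)$, and $w_N-w(\cdot/N)\to0$ uniformly, then
$$\mathbb P(h^{D_N}\ge w_N-m(N)\text{ on }A_N)\to\mathbb E\exp\Big(-\int_Ae^{\alpha w}d\mathsf M^D\Big)>0.$$
For a conformal bijection $F:D\to D'$, the pullback of $\mathsf M^{D'}$ has the law of $|F'|^4\mathsf M^D$. By (F5), changing $A_N$ at $o(N^2)$ sites does not affect the limit.

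**Lemma 1 (force).** Let $u$ be the mean of $Q(V,\varphi,w)$, and let $\rho=-\Delta u$ on $V$. Put $\theta(a)=\mathbb E[\xi\mid\xi\ge a]$ for a standard normal $\xi$. Then
$$\rho(x)=\mathbb E\,\theta\big(w(x)-\bar h(x)\big).\tag3$$
Thus $u$ is superharmonic in $V$, and harmonic where $w=-\infty$. If $\varphi=0$, then $\partial S_V/\partial w(x)=\rho(x)$ and $\mathcal E(u)\le2S_V(w)$.

*Proof.* Given all other sites, $h(x)-\bar h(x)$ is a standard normal conditioned to exceed $w(x)-\bar h(x)$. This gives (3). For $f$ supported in $V$,
$$\mathbb P(h^V\ge w+\varepsilon f)=\mathbb E\big[1_{h^V\ge w}\,e^{-\varepsilon\mathcal E(h^V,f)-\varepsilon^2\mathcal E(f)/2}\big].$$
So the derivative of $S_V$ in direction $f$ is $\mathcal E(u,f)=\langle\rho,f\rangle$. Finally, Jensen's inequality gives $e^{\mathcal E(u)}\le\mathbb E_Qe^{\mathcal E(h,u)}\le e^{S_V(w)}e^{\mathcal E(u)/2}$. ∎

**Lemma 2 (oscillation).** Let $\ell\ge1$ be an integer, $B=\Lambda_{2\ell}(x)\subset V$, and $h\sim Q(V,\varphi,w)$. Put $\zeta^\circ=H_B(h-\mathbb Eh)$. Then, with an absolute constant,
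$$\mathbb E\max_{y\in\Lambda_\ell(x)}|\zeta^\circ(y)-\zeta^\circ(x)|^2\le C.$$

*Proof.* Let $\mathfrak a$ be the potential kernel. On $\Lambda_{3\ell/2}(x)$ we have $G_B(y,z)=g\log\ell-\mathfrak a(y-z)+O(1)$. Hence $\operatorname{Var}(h^B(y)-h^B(x))\ge2\mathfrak a(y-x)-C$ there, while $\operatorname{Var}(h^V(y)-h^V(x))\le2\mathfrak a(y-x)$.

By the Markov property, $\operatorname{Var}(\zeta^\circ(y)-\zeta^\circ(x))\le C$ on $\Lambda_{3\ell/2}(x)$ when there is no wall. By (F2), the same holds with any wall. The mean value inequality bounds the maximum in the lemma by $C$ times the average over $\Lambda_{3\ell/2}(x)$. ∎

## 3. The height

**Lemma 3 (lift).** There are absolute constants $c_0\in(0,1)$ and $C_0$ with the following property. Let $u$ be the mean of $Q(V,\varphi,w)$, where $w=t$ on $B=\Lambda_{2\ell}(x)\subset V$. If $u(x)\le t+m(\ell)-C_0$, then $\min_{\partial B}u\le u(x)-c_0$.

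*Proof.* We may assume $u\ge u(x)-1$ on $\partial B$. Put $B'=\Lambda_\ell(x)$ and $\zeta=H_Bh$, so that $\mathbb E\zeta=H_Bu$.

The function $H_Bu-u(x)+1$ is nonnegative and harmonic in $B$. It is at most $1$ at $x$, because $u$ is superharmonic. By Harnack's inequality it is bounded on $B'$. By Lemma 2 and the last part of (F2), there is an absolute $C_1$ such that
$$\mathcal G=\Big\{\zeta(x)\le u(x),\ \max_{B'}|\zeta-\zeta(x)|\le C_1\Big\}$$
has probability at least $1/4$.

By (F4), there is an absolute $C_2>0$ such that
$$\mathbb P\big(\min_{B'}h^B\ge-m(\ell)+C_2\big)\le\tfrac23,\qquad \mathbb P\big(\min_{B'}h^B\ge-m(\ell)-C_2\big)\ge\tfrac56.$$
Set $C_0=C_1+C_2$. Freeze $\zeta$ and consider the convex increasing function
$$s(a)=S_B(t+a-\zeta\text{ on }B').$$
Put $a_0=\zeta(x)-t-m(\ell)$. On $\mathcal G$ we have $s(a_0+C_0)\ge\log\frac32$ and $s(a_0-C_0)\le\log\frac65$. The hypothesis on $u(x)$ gives $a_0+C_0\le0$ on $\mathcal G$. By convexity,
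$$s'(0)\ge\frac{\log(5/4)}{2C_0}\quad\text{on }\mathcal G.$$

Given $h$ off $B$, the field $h-\zeta$ has law $Q(B,0,t-\zeta)$. Removing the wall off $B'$ lowers its mean. By Lemma 1, the resulting mean at $x$ is $\sum_{y\in B'}G_B(x,y)\rho(y)$, where $\rho\ge0$ has total mass $s'(0)$. In two dimensions, $G_B(x,y)\ge c$ for $y\in B'$. Therefore
$$u(x)-H_Bu(x)\ge c\,\mathbb E s'(0)\ge c_0.$$
Since $H_Bu(x)$ is an average of $u$ over $\partial B$, the lemma follows. ∎

**Proposition 4.** Suppose $w=t$ on $A\subset V$. For every boundary condition $\varphi$, the mean $u$ of $Q(V,\varphi,w)$ satisfies
$$u(x)\ge t+m(d_A(x))-C\qquad(x\in A),$$
with an absolute constant $C$.

*Proof.* Fix $\varepsilon\in(0,1/6)$ with $-\kappa\log(1-3\varepsilon)<c_0$. Let $x$ maximize $v=t+m(d_A)-u$ over $A$, and put $d=d_A(x)$. If $\varepsilon d<1$, then $v(x)\le m(1/\varepsilon)$ because $u\ge t$ on $A$.

Otherwise let $\ell=\lfloor\varepsilon d\rfloor$, and suppose $u(x)\le t+m(\ell)-C_0$. Lemma 3 gives a point $y$ with $|y-x|_\infty\le3\varepsilon d$ and $u(y)\le u(x)-c_0$. Then $y\in A$, and (1) gives $v(y)>v(x)$, a contradiction. Hence $v(x)\le m(d)-m(\ell)+C_0\le C$. ∎

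**Proof of Theorem 1.** The lower bound is Proposition 4. For the upper bound, let $u(x)$ be the mean in the theorem and let $W=\Lambda_{2R}(0)$. For $y\in\Lambda_R(0)$, the translate $V+y-x$ lies in $W$. A field with law $Q(W,0,0\text{ on }W)$ is nonnegative outside this translate. By the Markov property and (F1), its mean at $y$ is at least $u(x)$.

By (F4), choose $b=m(R)+C\ge0$ with $S_W(-b)\le1$. Let $v$ be the mean of $Q(W,0,-b)$. Raising the boundary condition from $0$ to $b$ gives $u(x)\le b+v(y)$ for all $y\in\Lambda_R(0)$. Lemma 1 gives $\mathcal E(v)\le2$. By Poincaré's inequality, the average of $v$ over $\Lambda_R(0)$ is at most $C$. ∎

## 4. The scaling limit

### 4.1 Comparing rough and constant boundary values

Fix a domain $U$ and a small $\varepsilon>0$. Put
$$B=\{x\in U_N:\operatorname{dist}(x/N,U^c)\ge\varepsilon\},\qquad Z^\varphi\sim Q(U_N,\varphi,-m(N)\text{ on }B).$$
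For $x\in B$, let $q_x(y)$ be the probability that the walk from $x$ leaves $U_N$ at $y$ without returning to $B$. Let $p(x)=\sum_yq_x(y)$. When $p(x)>0$, define the boundary average
$$\xi^\varphi(x)=\frac1{p(x)}\sum_yq_x(y)\varphi(y).$$
Maxima over $x$ below are over such points.

**Lemma 5.** (a) Let $\varphi$ be an integrable random boundary condition and let $b$ be a constant. Then, on $B$,
$$-\max_x\mathbb E(b-\xi^\varphi(x))_+\le\mathbb EZ^\varphi-\mathbb EZ^b\le\max_x\mathbb E(\xi^\varphi(x)-b)_+.$$

(b) If $U\Subset D$, $\varphi=h^{D_N}$ and $N\ge N_0(\varepsilon)$, then $\operatorname{Var}\xi^\varphi(x)\le C\log(1/\varepsilon)$. The constant $C$ does not depend on $\varepsilon$.

*Proof.* (a) Write $G=G_{U_N}$. Decomposing the walk at its last visit to $B$ gives $H_{U_N}\varphi=G(p\xi^\varphi)$ on $B$. In particular, $Gp=1$ on $B$. So, on $B$, the field $Z^\varphi$ has the law in (F1) with source $p\xi^\varphi$.

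Let $j,j'$ be two sources and put $\tau=(j-j')_+$. The field with source $j$ is dominated by the field with source $j'+\tau$. The latter equals $G\tau$ plus the field with source $j'$ and wall lowered by $G\tau$. By (F1), the mean with source $j$ exceeds the mean with source $j'$ by at most $G\tau$. Apply this to $p\xi^\varphi$ and $pb$ in both orders, average over $\varphi$, and use $Gp=1$.

(b) Stop the walk from $x$ when it first comes within distance $\varepsilon N/2$ of $NU^c$. Let $\pi(z)$ be the probability that it stops at $z$ without having returned to $B$. By the exterior cone condition, the walk from such a $z$ leaves $U_N$ before hitting $B$ with probability at least $c$. Writing $H(z,\cdot)$ for the exit distribution of $U_N$, we get
$$q_x\le\sum_z\pi(z)H(z,\cdot),\qquad p(x)\ge c\sum_z\pi(z).$$
For $y'\in\partial U_N$ we have $|z-y'|\ge\varepsilon N/3$, and so
$$\sum_yH(z,y)G_{D_N}(y,y')=G_{D_N}(z,y')\le C\log(1/\varepsilon).$$
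Since $G_{D_N}\ge0$, the variance bound follows. ∎

### 4.2 Proof of Theorem 2

Let
$$X_N(D,A,\lambda)\sim Q(D_N,-\lambda,-m(N)\text{ on }A_N).$$
This is $h^{D_N}-\lambda$ given $\Omega_N(\lambda)$. It is stochastically decreasing in $\lambda$. Put $Y_N(A)=X_N(A,A,m(N))$, the field whose boundary values equal the wall. By the Markov property and (F1), for $U\Subset A$ and large $N$,
$$Y_N(U)\preceq X_N(D,A,\lambda)\quad\text{on }U_N\cup\partial U_N,\text{ for every }\lambda.\tag4$$

We allow continuous, compactly supported test functions. If $X\preceq X'$ on the support of $f$, a monotone coupling bounds the Wasserstein distance:
$$W_1(X[f],X'[f])\le\mathbb EX'[|f|]-\mathbb EX[|f|].\tag5$$
The main task is therefore to identify the limiting means.

**Step 0: fixed boundary values.** Let $b$ be harmonic near $\overline D$. Shifting $\Phi^D$ by $G^Df$ multiplies $\mathsf M^D$ by $e^{-\alpha G^Df}$. By the Cameron–Martin formula, the Laplace transform of $\mathcal L(D,A,b)$ at $f$ is
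$$e^{\int bf+\frac12\int fG^Df}\ \frac{\mathbb E\exp(-\int_Ae^{-\alpha(b+G^Df)}d\mathsf M^D)}{\mathbb E\exp(-\int_Ae^{-\alpha b}d\mathsf M^D)}.\tag6$$

The same formula on the lattice writes the Laplace transform of $Q(D_N,b(\cdot/N),-m(N)\text{ on }A_N)$ as a Gaussian factor times a ratio of two wall probabilities. The lattice versions of $b$ and $G^Df$ converge uniformly. By (F6), this transform converges to (6). So the laws and the means converge.

Put $\mu_\lambda(D,A;f)=\lim_N\mathbb EX_N(D,A,\lambda)[f]$. For $0\le f\in C_c(A)$, this decreases in $\lambda$ and is bounded below by Proposition 4. Call its limit $\mu(D,A;f)$, and write $\mu(A;f)=\mu(A,A;f)$. Both $\mu_0$ and $\mu_0-\mu$ are positive linear functionals, so $\mu$ is locally a signed measure.

**Step 1: analytic domains.** Let $F:U\to U'$ be a conformal bijection between domains bounded by analytic curves. Then $\log|F'|$ is harmonic near $\overline U$. By (6), (F6) and $\alpha\kappa=4$, the map $\Psi\mapsto\Psi\circ F-\kappa\log|F'|$ sends $\mathcal L(U',U',-\lambda)$ to
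$$\mathcal L(U,U,-\lambda-\kappa\log|F'|).\tag7$$
By (F1), the lattice approximations of (7) lie between $X_N(U,U,\lambda+C)$ and $X_N(U,U,\lambda-C)$. Letting $\lambda\to\infty$ shows that $\mu(U;\cdot)$ obeys the transformation rule of part 3.

The function $\kappa\log\operatorname{crad}(\cdot,U)$ obeys the same rule. In the disc, their difference is therefore a distribution invariant under composition with Möbius automorphisms. It is thus a constant $c_\star$. Hence, for every analytic $U$,
$$\mu(U;f)=\nu(U;f):=\int f(z)\big(\kappa\log\operatorname{crad}(z,U)+c_\star\big)dz.\tag8$$

We define $\nu$ by this formula for all domains. Every domain can be approximated from inside and from outside by analytic ones. By Carathéodory's kernel theorem, $\nu$ is continuous under both approximations.

**Step 2: lower bound.** We claim that for any domains $U\Subset A$ and $0\le f\in C_c(U)$,
$$\liminf_N\mathbb EY_N(A)[f]\ge\mu(U;f).\tag9$$
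Take $\lambda$ large. Use §4.1 with $\varepsilon=e^{-3\alpha\lambda}$ and $\varphi=Y_N(A)$. Theorem 1 gives $|\mathbb E\xi^\varphi(x)|\le C$. Lemma 5(b) and (F2) then give, for $s>0$,
$$\mathbb E(-\lambda-\xi^\varphi(x))_+\le s^{-1}\mathbb Ee^{s(-\lambda-\xi^\varphi(x))}\le s^{-1}e^{-s\lambda+Cs+Cs^2\lambda}.$$
For a small fixed $s$, this is at most $Ce^{-c\lambda}$. Given its values off $U_N$, the field $Y_N(A)$ dominates $Z^\varphi$. By Lemma 5(a),
$$\mathbb EY_N(A)\ge\mathbb EZ^{-\lambda}-Ce^{-c\lambda}\quad\text{on }B.$$

The field $X_N(U,U,\lambda)$ is $Z^{-\lambda}$ conditioned to exceed $-m(N)$ also on $U_N\setminus B$. This set has at most $C\varepsilon N^2$ sites. By FKG and (F5), the additional event fails with probability at most $C\varepsilon^{1/2}e^{\alpha\lambda}=Ce^{-\alpha\lambda/2}$. By (F2), $Z^{-\lambda}[f]$ has bounded variance, so Cauchy–Schwarz gives
$$\mathbb EX_N(U,U,\lambda)[f]-\mathbb EZ^{-\lambda}[f]\le C_fe^{-\alpha\lambda/4}.$$
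Let $N\to\infty$ and then $\lambda\to\infty$ to obtain (9).

**Step 3: upper bound.** We claim that for $A\Subset U\Subset D$ and $0\le f\in C_c(A)$,
$$\mu(D,A;f)\le\mu(U;f).\tag{10}$$
Fix $\varepsilon<\operatorname{dist}(U,D^c)$ so small that $A_N\subset B$. Let $\varphi\sim Q(D_N,-\lambda,-m(N)\text{ on }B)$, with mean $u^\lambda$. This field dominates $X_N(D,A,\lambda)$.

By (F6) and Lemma 1, $\mathcal E(u^0)\le C$. Also $u^0$ is harmonic within distance $\varepsilon N/2$ of $\partial U_N$. The Poincaré and mean value inequalities give $u^0\le C$ on $\partial U_N$.

For $\lambda>0$, the difference $u^\lambda-u^0$ is nonpositive on $B$, equals $-\lambda$ off $D_N$, and is harmonic in between. From $\partial U_N$, the walk leaves $D_N$ before hitting $B$ with probability at least $c$. Hence $u^\lambda\le C-c\lambda$ on $\partial U_N$.

So $\xi^\varphi(x)$ has mean at most $C-c\lambda$. Its variance is bounded, by Lemma 5(b) and (F2). For fixed $\lambda'$ it follows that $\max_x\mathbb E(\xi^\varphi(x)+\lambda')_+\to0$ as $\lambda\to\infty$, uniformly in large $N$. By the Markov property, $u^\lambda=\mathbb EZ^\varphi$ on $B$. Lemma 5(a) and $Z^{-\lambda'}\preceq X_N(U,U,\lambda')$ now give $\mu(D,A;f)\le\mu_{\lambda'}(U,U;f)$. Letting $\lambda'\to\infty$ proves (10).

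**Step 4: the limiting mean.** Let $0\le f\in C_c(A)$. Take $U\Subset U'\Subset A$ with $U$ analytic. Combine (4) for $U'$ with (9) and (8), and let $U\uparrow A$. For every sequence $\lambda_N$,
$$\liminf_N\mathbb EX_N(D,A,\lambda_N)[f]\ge\nu(A;f).$$

We also have $\mu(D,A;f)\le\nu(A;f)$. If $A\Subset D$, this follows from (10) and (8) with analytic $U\downarrow A$. If $A=D$, take $A\Subset U'\Subset U$ with $U$ analytic. Then (9), (4) and (8) give
$$\mu(A;f)\le\liminf_N\mathbb EY_N(U')[f]\le\mu(U;f)=\nu(U;f),$$
and we let $U\downarrow A$.

If $\lambda_N\to\infty$, then for each fixed $\lambda$ we eventually have $X_N(D,A,\lambda_N)\preceq X_N(D,A,\lambda)$. Together these bounds give
$$\lim_N\mathbb EX_N(D,A,\lambda_N)[f]=\mu(D,A;f)=\nu(A;f).\tag{11}$$

**Step 5: parts 1–3.** By (5) and (11),
$$\limsup_NW_1\big(X_N(D,A,\lambda_N)[f],X_N(D,A,\lambda)[f]\big)\le\mu_\lambda(D,A;|f|)-\nu(A;|f|).$$
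The right side tends to $0$ as $\lambda\to\infty$. By Step 0 and completeness of $W_1$, the limits in parts 1 and 2 exist and agree.

By (F2), the limit has second moment at most $\int fG^Df+\nu(A;f)^2$. Its characteristic functional is therefore continuous, and Minlos' theorem provides a random distribution $\Psi_{D,A}$.

By (4), (5) and (11), for $U\Subset A$ containing the support of $f$,
$$W_1(\Psi_{D,A}[f],\Psi_{U,U}[f])\le\nu(A;|f|)-\nu(U;|f|).$$
Hence $\Psi_{D,A}=\lim_{U\uparrow A}\Psi_{U,U}$ does not depend on $D$. We call it $\Psi_A$.

For analytic domains, part 3 follows from (5) and the two-sided bound after (7). For general $A$, apply this to analytic $U\uparrow A$ and their images $F(U)\uparrow A'$.

**Step 6: part 4.** Let $v_N^U=\mathbb EY_N(U)$. If $U\Subset U'$, there is $\delta>0$ such that
$$v_N^U(x)\le v_N^{U'}(y)\quad\text{for }x\in U_N,\ |x-y|\le\delta N.$$
Indeed $U_N+y-x\subset U'_N$, so the proof of (4) applies. Average this inequality over $y$, or over $x$, against a bump function near $z$. Then use (11) and continuity of the conformal radius. For every domain $U\ni z$ we obtain
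$$v_N^U(x_N)\to\kappa\log\operatorname{crad}(z,U)+c_\star.$$

Now let $u_N=\mathbb EX_N(D,A,\lambda_N)$ and $U\Subset A$. By (4), $u_N-v_N^U\ge0$ on $U_N$. Since $\theta$ is increasing, (3) and (4) show that this difference is subharmonic there. Fix a bump function $f\ge0$ that is positive near $z$. The mean value inequality gives
$$0\le(u_N-v_N^U)(x_N)\le C_f\,(u_N-v_N^U)[f]\longrightarrow C_f\big(\nu(A;f)-\nu(U;f)\big).$$
Letting $U\uparrow A$ proves part 4.

**Step 7: part 5.** Suppose $\Psi_A$ is Gaussian, with covariance form $\Gamma$. Write $Y=Y_N(A)$. By (F2), exponential moments of $Y[f]$ pass to the limit.

Take $U\Subset A$ and $0\le f\in C_c(U)$. Condition off $U_N$ and remove the wall in $U_N$. By (F1), Jensen's inequality and Theorem 1,
$$\log\mathbb Ee^{sY[f]}\ge-C_fs+\tfrac12s^2\operatorname{Var}h^{U_N}[f]\qquad(s>0).$$
Letting $N\to\infty$ and then $s\to\infty$ gives $\Gamma(f,f)\ge\int fG^Uf$. Let $U\uparrow A$ and compare with (F2). This gives $\Gamma(f,f)=\int fG^Af$ for $f\ge0$. By polarization, $\Gamma(f,f')>0$ for all nonzero $f,f'\ge0$.

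Choose $f'$ supported in a disc $U\Subset A$ disjoint from the support of $f$. By Proposition 4, the conditional mean of $Y[f']$ given the field off $U_N$ is at least $-C$. Hence
$$\frac{\mathbb E\big[\Psi_A[f']\,e^{-s\Psi_A[f]}\big]}{\mathbb Ee^{-s\Psi_A[f]}}\ge-C\quad\text{for all }s.$$
For a Gaussian field, the left side equals $\mathbb E\Psi_A[f']-s\Gamma(f,f')$, which tends to $-\infty$. This is a contradiction. ∎

## 5. The probability in the bulk

Lower bounds on probabilities come from the next estimate. Its proof uses the chaining method familiar from Gaussian small-ball problems.

**Lemma 6 (tube).** Let $R\subset A\subset V$ lie in a lattice square of side $\ell_0$, a power of $2$. Let $n_\ell$ count its dyadic subsquares of side $\ell$ that contain some $x\in R$ with $d_A(x)<\ell$. There are absolute constants $C,C_3>0$ such that, for $r\ge1$,
$$-\log\mathbb P\big(|h^V|\le m(d_A\vee r)+C_3\text{ on }R\big)\le C+C\sum_{\text{dyadic }\ell\in(r,\ell_0]}n_\ell\log(2\ell/r).$$

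*Proof.* For each dyadic square $P$ of side $\ell$, choose $x_P\in P$. Put $P^*=\Lambda_{2\ell}(x_P)$ and $T_P=H_{P^*}h(x_P)$. By (F3), we may enlarge $V$ to $P_0^*$, where $P_0$ is the initial square. Then $T_{P_0}=0$.

Starting from $P_0$, split a square into four whenever its side $\ell$ exceeds $r$ and it is counted by $n_\ell$. Every $x\in R$ ends in an unsplit square of side at most $d_A(x)\vee r$.

If $P$ has parent $\hat P$, then $P^*\subset\hat P^*$. By the Markov property and Lemma 2,
$$\operatorname{Var}(T_P-T_{\hat P})\le G_{\hat P^*}(x_P,x_P)-G_{P^*}(x_P,x_P)+C\le C.$$
We impose two kinds of symmetric convex events.

* For each child $P$ of a split square $\hat P$ of side $\ell$, require $|T_P-T_{\hat P}|\le r/\ell$. This has probability at least $cr/\ell$.
* For each final square $P$ of side $\ell$, require $\max_P|h-T_P|\le m(\ell)+C$. For large $C$ this has probability at least $1/2$, by (F4) and Lemma 2.

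The first events give $|T_P|\le2$ for all final squares, so together the events imply the tube event. There are at most $1+3\sum_{\ell>r}n_\ell$ final squares. The correlation inequality in (F3) finishes the proof. ∎

For a domain $A$, write $d=d_{A_N}$ and $f_r=m(d\vee r)-m(r)$. Take $\ell_0\asymp N$. The Lipschitz boundary gives $n_\ell\le CN/\ell$ and $|\{x\in A_N:d(x)\le\ell\}|\le CN\ell$. Also $|\nabla f_r|\le C/(d\vee r)$, and $f_r=0$ where $d\le r$. Summing over dyadic scales gives, for $1\le r\le N$,
$$-\log\mathbb P\big(|h^{D_N}|\le m(d\vee r)+C_3\text{ on }A_N\big)\le CN/r,\qquad\mathcal E(f_r)\le CN/r.\tag{12}$$

Upper bounds on probabilities come from integrating the force. For $K\subset V$, let $\psi_K$ be the probability of hitting $K$ before leaving $V$. Let $e_K=-\Delta\psi_K$ on $V$ be the equilibrium measure. Its mass is $\operatorname{cap}(K)=\mathcal E(\psi_K)$. Let $u$ be the mean of $Q(V,0,t\text{ on }A)$. Lemma 1 gives
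$$\frac d{dt}S_V(t\text{ on }A)=\sum_x\rho(x)\ge\langle\rho,\psi_K\rangle=\langle u,e_K\rangle\ge\operatorname{cap}(K)\min_Ku.\tag{13}$$
The first inequality is an equality when $K=A$.

**Proof of Theorem 3.** Capacities are now relative to $D_N$. For $1\le r\le cN$,
$$|\operatorname{cap}(\{d\ge r\})-\mathrm{Cap}|\le Cr/N.\tag{14}$$
To see this, note that the piecewise linear interpolation of a lattice function $f$ has Dirichlet integral exactly $4\mathcal E(f)$. Conversely, averaging $\psi(\cdot/N)$ over unit cells gives a lattice function with $4\mathcal E\le\int|\nabla\psi|^2$, by Cauchy–Schwarz. So the lattice capacity lies between continuum capacities of pairs whose boundaries have been moved by $O(r/N)$. The flow of a smooth vector field transverse to the two Lipschitz boundaries produces such moves with bi-Lipschitz constant $1+O(r/N)$. This proves (14).

Put $s(\lambda)=-\log\mathbb P(\Omega_N(\lambda))$, $r=N/\lambda$, and $a=a(\lambda)=\lambda-m(N)+m(r)$. By (1) and $\kappa<e$, we have $0\le a\le\lambda$ and $a'\le1$.

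*Lower bound on $s$.* Proposition 4 gives $u\ge a-C$ on $\{d\ge r\}$. By (13) and (14), for $\lambda$ above a large constant,
$$s'(\lambda)\ge\mathrm{Cap}\cdot a-C\ge\mathrm{Cap}\cdot aa'-C.\tag{15}$$
Integrating and using $s\ge0$ gives $s(\lambda)\ge\frac12\mathrm{Cap}\,a^2-C\lambda$.

*Upper bound on $s$.* Let $f=(a+C_3)\psi_{A_N}+f_r$. If $h^{D_N}-f$ lies in the tube (12), then $\Omega_N(\lambda)$ holds. Every edge on which $f_r$ varies has both ends in $A_N$, so $\mathcal E(\psi_{A_N},f_r)=0$. By (F3), (12) and (14),
$$s(\lambda)\le\tfrac12\operatorname{cap}(A_N)(a+C_3)^2+C\lambda\le\tfrac12\mathrm{Cap}\,a^2+C\lambda.$$
For $\lambda=m(N)$ we have $a=\kappa\log N-\frac{11}8\kappa\log\log N+O(1)$. Since $\kappa^2/2=4/\pi$, the hard-wall formula follows.

*Height at the edge.* Put $t=\lambda-m(N)$. Shifting by $t\psi_{A_N}$ gives
$$s(\lambda)-\tfrac12\operatorname{cap}(A_N)t^2=-\log\mathbb E\big[e^{-t\langle h^{D_N},e_{A_N}\rangle}1_{h^{D_N}\ge0\text{ on }A_N}\big].$$
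Hence $\tilde s(\lambda)=s(\lambda)-\frac12\operatorname{cap}(A_N)\lambda^2$ is concave. For $\lambda\le\sqrt N$, the estimate just proved gives $\tilde s(\lambda)=-\kappa\,\mathrm{Cap}\,\lambda\log\lambda+O(\lambda)$. Therefore
$$\tilde s'(\lambda)\le\frac{\tilde s(\lambda)-\tilde s(\lambda/2)}{\lambda/2}=-\kappa\,\mathrm{Cap}\log\lambda+O(1).$$
With (15), this gives $\langle u,e_{A_N}\rangle=s'(\lambda)=\operatorname{cap}(A_N)(\lambda-\kappa\log\lambda+O(1))$. Take $\lambda=m(N)$. ∎

## 6. Proof of Theorem 4

Write $d=d_{V_N}$. Let $S(N,r)=-\log\mathbb P(M_N\le m(r))$, which is the cost of the wall $-m(r)$ on $V_N$. The box $V_N$ is a translate of $D_{N+2}$ for the unit square $D$, so (F6) and (12) apply.

### Order of magnitude

For wall heights $t\in[-m(r)-1,-m(r)]$, Proposition 4 and (1) give $u\ge1$ on $\{d\ge Cr\}$. This set has capacity at least $cN/r$, by Cauchy–Schwarz along the columns joining it to the bottom side. Integrating (13) gives $S(N,r)\ge cN/r$.

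If $m(r)\ge C_3$, choose $r'\asymp r$ with $m(r')+C_3=m(r)$. The tube (12) at scale $r'$, shifted by $f_{r'}$, lies above $-m(r)$. If $m(r)<C_3$, take $r'=1$ and shift by $f_1+C_31_{V_N}$. In both cases, (F3) gives $S(N,r)\le CN/r$.

### Existence of the constant

All limits below are as $r\to\infty$ and $n=N/r\to\infty$. Let $\sigma^-$ and $\sigma^+$ be the lower and upper limits of $S(N,r)/n$. Both lie in $(0,\infty)$.

For $|a|\le1$ and $R\subset V_N$, let $s_R(a)$ be the cost of the wall $-m(r)+a$ on $R$. If $m(r_a)=m(r)-a$, then $r_a/r\to e^{-a/\kappa}$. So the lower and upper limits of $s_{V_N}(a)/n$ are $\sigma^-e^{a/\kappa}$ and $\sigma^+e^{a/\kappa}$.

Fix $\eta\in(0,1)$, $K\ge10$ and $L\ge K^2$, and put $\ell=\lfloor Lr\rfloor$. Along the bottom side, place the lattice boxes $(i\ell,(i+1)\ell)\times(0,\ell)$ for $1\le i\le\lfloor N/\ell\rfloor-2$. Do the same on the other sides by rotation. This gives pairwise nonadjacent boxes $B_1,\dots,B_k$, with $k\sim4n/L$.

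In the coordinates of $B_i$, with $x_2=0$ on $\partial V_N$, let
$$W_i=\{\ell/K<x_1<\ell-\ell/K,\ 0<x_2<K\ell/L\}.$$
Put $W=\bigcup_iW_i$ and $R=V_N\setminus W$. We have $m(\ell)-m(r)\to\kappa\log L$. By (F6), the single-box cost $S_{B_i}(-m(r)\text{ on }W_i)$ converges to a finite number $\beta=\beta(K,L)$.

**Step 1: the wall off $W$ costs little.** We claim that eventually, for $|a|\le1$,
$$s_W(a)\le s_{V_N}(a)\le s_W(a)+Cn(\log K)^2/K,\tag{16}$$
with $C$ independent of $K$ and $L$. By FKG, it suffices to bound $s_R(1)$.

Choose $r'\asymp r$ with $m(r')+C_3=m(r)-1$. The points of $R$ with $d<Kr/2$ lie over boundary gaps of total length at most $CN/K$. Each gap has length at least $Kr$. So in Lemma 6 we have $n_j\le CN/(Kj)$ for sides $j\le Kr/2$, and $n_j\le CN/j$ in general. The tube on $R$ at scale $r'$ therefore costs at most $Cn(\log K)/K$.

Shift this tube by $\chi f_{r'}$, where $\chi=(1-4\operatorname{dist}(\cdot,R)/(Kr))_+$. The shifted tube lies above $-m(r)+1$ on $R$. The same counting shows that $|\nabla f_{r'}|^2$ sums to at most $Cn/K$ over the support of $\chi$.

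The function $\chi$ varies only on the at most $CNKr$ edges touching $W$. On these edges, $f_{r'}\le C\log K$ and $|\nabla\chi|\le4/(Kr)$. Thus $\mathcal E(\chi f_{r'})\le Cn(\log K)^2/K$, and (F3) gives (16).

**Step 2: harmonic functions are small on $W$.** Let $U=\bigcup_iB_i$. Let $\zeta$ be harmonic in $U$ and vanish off $V_N$. In the coordinates of $B_i$, put
$$\Gamma_i=\{\ell/(2K)\le x_1\le\ell-\ell/(2K),\ 0<x_2\le\ell/2\}.$$
Odd reflection extends $\zeta$ harmonically across $x_2=0$. Summing the interior gradient estimate over at most $K\ell/L$ vertical steps gives
$$\max_{W_i}\zeta^2\le\frac{C_K}{L^2}\operatorname{avg}_{\Gamma_i}\zeta^2.\tag{17}$$
Cauchy–Schwarz along columns gives
$$\sum_i\operatorname{avg}_{\Gamma_i}\zeta^2\le C\mathcal E(\zeta).\tag{18}$$

From now on let $\zeta=H_Uh^{V_N}$. Then $h^{V_N}=\zeta+\sum_ih^{B_i}$, with independent summands.

**Step 3: upper bound.** For $x\in\Gamma_i$,
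$$\operatorname{Var}\zeta(x)\le\max_{z\in\partial B_i\cap V_N}G_{V_N}(z,x)\le C_K.$$
The last bound follows by comparison with the half-plane Green function $\mathfrak a(z-\bar x)-\mathfrak a(z-x)$, where $\bar x$ is the reflection of $x$.

By (17), for large $L$ each event $\{\max_{W_i}|\zeta|\le\eta\}$ has probability at least $1/2$. By (F3), they all hold with probability at least $2^{-k}$. Requiring also that $h^{B_i}\ge-m(r)$ on each $W_i$ gives
$$s_W(-\eta)\le k(\beta+\log2+o(1)).\tag{19}$$

**Step 4: lower bound.** Let $Q=Q(V_N,0,-m(r)+\eta\text{ on }W)$, with mean $u$. Define the convex function
$$T(\zeta)=\sum_iS_{B_i}(-m(r)+\eta-\zeta\text{ on }W_i).$$
The law of $\zeta$ under $Q$ has density $e^{s_W(\eta)-T(\zeta)}$ with respect to its free law. Nonnegativity of relative entropy and Jensen's inequality give
$$s_W(\eta)\ge\mathbb E_QT(\zeta)\ge T(H_Uu).$$

By Lemma 1, $\mathcal E(H_Uu)\le\mathcal E(u)\le2s_W(\eta)\le Cn$. By (17) and (18), at most $C_Kk/(L\eta^2)$ indices have $\max_{W_i}|H_Uu|>\eta$. Every other index contributes at least $\beta+o(1)$ to $T(H_Uu)$. Hence
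$$s_W(\eta)\ge k\Big(1-\frac{C_K}{L\eta^2}\Big)(\beta+o(1)).\tag{20}$$

**Conclusion.** By (16), (19) and (20),
$$\sigma^+e^{-\eta/\kappa}\le\frac{4(\beta+\log2)}L+\frac{C(\log K)^2}K,\qquad\sigma^-e^{\eta/\kappa}\ge\Big(1-\frac{C_K}{L\eta^2}\Big)\frac{4\beta}L.$$
Eliminate $\beta$ and let $L\to\infty$. Then let $K\to\infty$ and $\eta\to0$. This gives $\sigma^+\le\sigma^-$, which proves (2).

The first two consequences follow by solving $m(r)=m(N)-\lambda$ and $m(r)=x\kappa\log N$ for $r$. For the third, (2) and (F6) give
$$-\log\mathbb E\exp(-e^{\alpha\lambda}\mathsf M^D(D))\sim\sigma e^{\lambda/\kappa}\qquad(\lambda\to\infty).$$
Since $\alpha\kappa=4$, this says $-\log\mathbb Ee^{-s\mathsf M^D(D)}\sim\sigma s^{1/4}$ as $s\to\infty$. De Bruijn's Tauberian theorem [BGT, Theorem 4.12.9] states that this is equivalent to
$$-\log\mathbb P(\mathsf M^D(D)\le\varepsilon)\sim\sup_{s>0}(\sigma s^{1/4}-s\varepsilon)=3(\sigma/4)^{4/3}\varepsilon^{-1/3}.\qquad∎$$
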